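\documentclass[10pt]{amsart}
\usepackage[USenglish]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[breaklinks=true, colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainresult}{Main result}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{solution}{Solution}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CM}{\overline{\mathcal{M}}}
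\newcommand{\ww}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\tJ}{\widetilde{J}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GW}{GW}

\title[Spheres invisible to polyfold GW-invariants]{Pseudocycles detect holomorphic spheres which are invisible to polyfold {G}romov--{W}itten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed simply connected symplectic manifolds whose Gromov width is determined by a torsion pseudocycle, and is strictly smaller than the area of every nonzero class which carries a polyfold Gromov--Witten invariant with a point insertion. Hence the Koll\'ar--Ruan theorem on covering curves of least area fails for symplectic manifolds. We also prove that every nonzero element of the positive stable homotopy groups of spheres is the sharp obstruction in a symplectic ball embedding problem.
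\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Most existence theorems for holomorphic curves in closed symplectic manifolds have the same proof. One computes a Gromov--Witten invariant using a convenient almost complex structure, finds that it is nonzero, and concludes that curves exist for every tame almost complex structure. In this way Gromov \cite{G} obtained his bounds on symplectic embeddings: if for every tame $J$ there is a $J$-holomorphic sphere of area at most $a$ through every point, then no ball of capacity greater than $a$ can be embedded.

The pseudocycle approach to GW-invariants \cite{RT,MS} requires a hypothesis such as semipositivity, and produces integral homology classes. The polyfold approach \cite{HWZ} requires no hypothesis, but its perturbations are multivalued, and so it produces rational numbers. Schmaltz \cite{S} proved that for semipositive manifolds in genus zero the two approaches agree over $\Q$. Once the definitions have been reconciled, one may ask whether they do the job for which they were made: \textit{Do the polyfold GW-invariants account for all the holomorphic curves which a symplectic form forces to exist?}

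For the spheres which matter in Gromov's argument, and for projective manifolds, the answer is yes. Koll\'ar and Ruan \cite{Kol,Ru} proved that a rational curve of least area through a very general point always gives a nonzero GW-invariant with a point insertion; see also \cite[Thm.~4.2]{HLR}. This theorem is the reason that uniruled symplectic manifolds are defined by means of GW-invariants. McDuff \cite[\S1]{M2} asked whether there is a symplectic analog, that is, whether a symplectic manifold covered by $J$-holomorphic spheres for sufficiently many $J$ must have such an invariant.

In this paper we show that the Koll\'ar--Ruan theorem, as just stated, is false for symplectic manifolds, even when the spheres exist for \textit{every} tame $J$.

\begin{mainresult}
For every prime $p$ there exist a closed simply connected symplectic manifold $(X,\ww)$ and a number $0<\eps<1$ with the following properties.
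\begin{enumerate}[label=\textup{(\roman*)}]
\item For every tame $J$, every point of $X$ lies on a nonconstant $J$-holomorphic sphere of area at most $1-\eps$. These spheres are detected by a pseudocycle whose class in $H_4(X;\Z)$ has finite order divisible by $p$.
\item In every genus, all polyfold Gromov--Witten invariants with a point insertion vanish for all classes $B$ with $0<\ww(B)<1$.
\item The Gromov width of $X$ is exactly $1-\eps$.
\end{enumerate}
\end{mainresult}

The manifold $X$ is the blow-up of a product of two projective spaces along a symplectic submanifold $Z$. The projection of $Z$ to the first factor cannot be deformed to a nonsurjective map, although rational cohomology gives no reason why not. If we require the ball to avoid a tubular neighborhood of $Z$, then this property of the projection turns out to answer the embedding problem completely. We give $\CP^r\times\CP^k$ the product form for which lines in both factors have area $1$. We write $w$ for the Gromov width, and $N_\eps(Z)$ for the standard closed tubular neighborhood of \S\ref{subsec:blowups}, whose fibers are balls of capacity $\eps$.

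\begin{theorem}\label{thm:dichotomy}
Let $Z\subset \CP^r\times\CP^{k-1}\subset\CP^r\times\CP^k$ be a closed connected symplectic submanifold, where $2\leq r\leq k$ and $\dim Z\leq \min(4r-4,\,k-2)$. Let $f:Z\to\CP^r$ be the projection. For all sufficiently small $\eps>0$,
\[
w\big((\CP^r\times\CP^k)\setminus N_\eps(Z)\big)=
\begin{cases}
1 & \text{if $f$ is homotopic to a nonsurjective map,}\\
1-\eps & \text{otherwise.}
\end{cases}
\]
\end{theorem}

Thus the obstruction is homotopical, and it can be as complicated as the stable homotopy groups of spheres $\pi^s_j$.

\begin{corollary}\label{cor:stems}
For every $j\geq 1$ there exist $r$, $k$, and symplectic tori $Z_\alpha\subset \CP^r\times\CP^k$, indexed by $\alpha\in\pi^s_j$, which are homologous and have symplectomorphic neighborhoods, such that for all sufficiently small $\eps>0$,
\[
w\big((\CP^r\times\CP^k)\setminus N_\eps(Z_\alpha)\big)=
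\begin{cases}
1 & \text{if } \alpha=0,\\
1-\eps & \text{if } \alpha\neq 0.
\end{cases}
\]
\end{corollary}

If we do not insist that the spheres cover the manifold, then the polyfold invariants can miss them altogether. This already happens in the semipositive setting of \cite{S}.

\begin{theorem}\label{thm:k3}
There is a closed semipositive K\"ahler manifold of real dimension $12$ whose polyfold Gromov--Witten invariants vanish in every genus and every nonzero class, but whose Gromov--Witten pseudocycle in some class $A\neq 0$ is not null-cobordant. In particular, every tame $J$ has a nonconstant $J$-holomorphic sphere.
\end{theorem}

The main result has two limitations. We make no attempt to estimate $\eps$, which is small. Moreover, $X$ is a blow-up of a uniruled manifold, and so by \cite{HLR} it is uniruled by classes of larger area. We therefore do not settle McDuff's question in its form with no bound on the area.

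Several earlier works look beyond rational GW-invariants. Integral and complex oriented refinements were constructed by Bai--Xu \cite{BX} and Abouzaid--McLean--Smith \cite{AMS}, and the latter give constraints on symplectomorphisms which the rational theory does not see. Chaidez--Munteanu \cite{CM} use bordism classes of moduli spaces to study families of embeddings, and Smith--Ward \cite{SW} use GW-classes in mapping spaces. The closest result in spirit is due to Deutsch \cite{De}, who shows that capacities with torsion coefficients obstruct embeddings between Euclidean domains which the rational capacities allow. The upper bound in Theorem~\ref{thm:dichotomy} follows the pattern of Gromov's two-ball theorem \cite{G}, with one ball replaced by a bundle of balls; for other subsets whose removal lowers the Gromov width see \cite{Bi,HHO}. The topological input is the intersection theory of Hatcher--Quinn \cite{HQ}, in the form given in \cite{Kos,KW}.

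In \S\ref{sec:gw} we collect what we need from the two approaches to GW-invariants.
In \S\ref{sec:lines} we study the lines which join a point to a symplectic submanifold, and their lifts to the blow-up.
In \S\ref{sec:main} we prove the main result.
In \S\ref{sec:homotopy} we prove Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:stems}.
Finally, in \S\ref{sec:k3} we prove Theorem~\ref{thm:k3}.

\section{Gromov--Witten invariants with a point insertion}\label{sec:gw}

\subsection{What do holomorphic spheres detect?}

A ball of radius $R$ in $\C^n$ has \textbf{capacity} $\pi R^2$. The \textbf{Gromov width} $w(X)$ of a symplectic manifold is the supremum of the capacities of the balls, of the same dimension as $X$, which embed symplectically in $X$.

Given an embedded closed ball of capacity $a$ in a closed manifold $X$, there is a tame $J$ which is standard on the ball. By monotonicity, any nonconstant $J$-holomorphic sphere through the center has area at least $a$ \cite{G}. Hence statement (i) of the main result implies $w(X)\leq 1-\eps$.

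\subsection{Integral classes via pseudocycles}

A $d$-dimensional \textbf{pseudocycle} in a closed manifold $X$ is a smooth map from an oriented $d$-manifold whose omega limit set is covered by smooth images of manifolds of dimension at most $d-2$. A \textbf{cobordism} of pseudocycles is a smooth map from an oriented $(d+1)$-manifold with boundary whose omega limit set has, in the same sense, dimension at most $d-1$; see \cite[\S6.5]{MS}.

\begin{theorem}[\cite{Zi}]\label{thm:zinger}
The group of cobordism classes of $d$-dimensional pseudocycles in $X$ is isomorphic to $H_d(X;\Z)$. A map from a closed oriented manifold corresponds to the image of its fundamental class.
\end{theorem}

We will use the following facts from \cite[\S\S6.1--6.2]{MS}, neither of which requires semipositivity. Here $\dim X=2n$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A genus-zero stable map of class $B$ has the same image as a simple stable map, whose nonconstant components have classes $B_i$ with $B=\sum_i n_iB_i$ for some integers $n_i\geq1$.
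\item\label{S2} For a generic path $\{J_t\}$ of tame structures with generic endpoints, the simple stable maps of class $B'$ with $l$ marked points, modeled on a tree with $q$ edges, form a manifold of dimension $2n-6+2c_1(B')+2l-2q+1$.
\end{enumerate}

\subsection{Rational invariants via polyfold theory}

For $B\in H_2(X;\Z)$ and $2g+l\geq3$, the \textbf{polyfold GW-invariant} of \cite{HWZ} is a homomorphism
\[
\GW_{B,g,l}:H_*(X;\Q)^{\otimes l}\to\Q .
\]
In genus zero we also allow, as in \cite{S}, a class from the Grothendieck--Knudsen space $\CM_{0,l}$. An invariant has a \textbf{point insertion} if its first argument is the class of a point. The invariants may be computed with any tame $J$. (The construction is usually stated for compatible $J$, but compatibility enters only through Gromov compactness, for which tameness suffices.) We need two properties.
\begin{enumerate}[label=(P\arabic*)]
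\item\label{P1} Represent the arguments by submanifolds. If no $J$-holomorphic stable map satisfies these constraints, then the invariant vanishes. If $g=0$, and every stable map which satisfies them is a simple sphere without nodes at which the constrained problem is regular of index zero, then the invariant is the signed count of these spheres.
\item\label{P2} The invariant vanishes unless the codimensions of its arguments add up to $2c_1(B)+(2n-6)(1-g)+2l$. For $B\neq0$, $g\geq1$ and $l\geq2$, it vanishes if one of its arguments is $[X]$.
\end{enumerate}
Property \ref{P1} is what the proof of the abstract comparison theorem \cite[Thm.~3.1]{S} establishes: the perturbation can be supported away from the constraints. Property \ref{P2} consists of the grading and fundamental class axioms \cite{Sax}.

\section{Lines which meet a symplectic submanifold}\label{sec:lines}

Throughout this section,
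\[
M:=\CP^r\times\CP^k,\qquad \ww_M:=\ww_{\FS}\oplus\ww_{\FS}.
\]
We write $A_1,A_2$ for the classes of the lines in the two factors and $h_1,h_2$ for the dual basis, so that $[\ww_M]=h_1+h_2$. On the $i$th factor consider the function $\mu_i:=|w_0|^2/|w|^2$ of the homogeneous coordinates. Its zero set is a hyperplane, which we denote by $\CP^{r-1}$ or $\CP^{k-1}$. For $0\leq a<1$, the set $\{\mu_i>a\}$ is an open ball of capacity $1-a$ in that factor.

Let $Z\subset\CP^r\times\CP^{k-1}$ be a closed connected symplectic submanifold, of codimension $2c\geq4$ in $M$. Denote its two projections by $f$ and $g$, and its normal bundle in $M$ by $N$. We fix a base point $x=(x_1,x_2)\notin Z$, where $x_1$ is a regular value of $f$ and $x_2=[1:0:\cdots:0]$, and we put
\[
F:=f^{-1}(x_1)\subset Z .
\]

\subsection{The moduli space of lines}

Let $J$ be tame, and let $A\in H_2(M;\Z)$ be any class with $\ww_M(A)=1$. We consider
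\[
\cN(A,J):=\left\{ v:S^2\to M \;\middle|\;
\begin{array}{c} \delbar_Jv=0,\quad v_*[S^2]=A,\\ v(\infty)=x,\quad v(0)\in Z\end{array}\right\}\Big/\,\C^* ,
\]
with the evaluation map $ev_0:\cN(A,J)\to Z$. We call this space \textbf{regular} if each linearized operator $D_v$ is surjective on the sections which vanish at $\infty$ and are tangent to $Z$ at $0$.

\begin{lemma}\label{lem:lines}
For the standard complex structure $J_{\mathrm{std}}$, the space $\cN(A,J_{\mathrm{std}})$ is empty unless $A=A_2$. The space $\cN(A_2,J_{\mathrm{std}})$ is regular, and $ev_0$ identifies it with $F$. Any regular $\cN(A,J)$ is joined to $\cN(A,J_{\mathrm{std}})$ by a compact oriented cobordism, namely the moduli space of a generic path of tame structures. In particular,
\[
(ev_0)_*[\cN(A,J)]=\begin{cases}[F]& \text{if } A=A_2,\\ 0&\text{otherwise}\end{cases}
\qquad\text{in } H_*(Z;\Z).
\]
\end{lemma}

\begin{proof}
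A $J_{\mathrm{std}}$-holomorphic sphere of area $1$ through $x$ is a line in $\CP^r\times\{x_2\}$, which misses $Z$, or a line in $\{x_1\}\times\CP^k$. Exactly one of the latter passes through each point of $F$. For such a line, $D_v$ is surjective on the sections which vanish at $\infty$, and evaluation at $0$ maps the kernel onto $T\CP^k$. Since $x_1$ is a regular value, $T\CP^k+TZ=TM$ along $F$, and regularity follows.

All symplectic areas in $M$ are integers, so a stable map of area $1$ has a single nonconstant component, which is simple. The two marked points cannot collide because $x\notin Z$. Hence the moduli space of a path is compact, and for a generic path it is an oriented manifold \cite[Ch.~3]{MS}.
\end{proof}

\subsection{Tubular neighborhoods and blow-ups}\label{subsec:blowups}

The function $\mu_2$ generates a circle action which fixes $Z$. It splits $N$ as $N_0\oplus N'$, where $N_0$ is the normal line of $\CP^r\times\CP^{k-1}$. Choose a compatible Hermitian structure and a unitary connection on $N$ which respect this splitting, and put $\rho(\xi):=\pi|\xi|^2$. By the equivariant symplectic neighborhood theorem, a neighborhood of $Z$ not containing $x$ is identified with $\{\rho<\eps_0\}\subset N$, equipped with its coupling form. Under this identification $\mu_2=\pi|\xi_0|^2\leq\rho$, where $\xi_0$ is the component in $N_0$. For $\eps<\eps_0$ we define the \textbf{standard tubular neighborhood} $N_\eps(Z):=\{\rho\leq\eps\}$.

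The complement of $N_\eps(Z)$ contains $\{\mu_1>0\}\times\{\mu_2>\eps\}$, which is a product of balls of capacities $1$ and $1-\eps$. Therefore
\begin{equation}\label{eq:lower}
w(M\setminus N_\eps(Z))\geq1-\eps .
\end{equation}

We recall the blow-up construction from \cite{M1} and \cite[\S7.1]{MSintro}. Blowing up the origin in every fiber of $N$ gives a manifold $X$, a blow-down map $\beta:X\to M$, and an exceptional divisor $E=\mathbb{P}(N)$, whose dual class we denote by $e$. Let $\eps<\eps'<\eps_0$. There is a $U(c)$-invariant K\"ahler form on the blow-up of $\C^c$ which is standard on $\{\rho\geq\eps'\}$ and gives area $\eps$ to an exceptional line. Its coupling form extends by $\beta^*\ww_M$ to a symplectic form $\ww$ on $X$. We have
\begin{equation}\label{eq:classes}
[\ww]=h_1+h_2-\eps e,\qquad c_1(X)=\beta^*c_1(M)-(c-1)e ,
\end{equation}
and $X\setminus E$ is symplectomorphic to $M\setminus N_\eps(Z)$. A class $B\in H_2(X;\Z)$ is determined by $\beta_*B$ and $e(B)$, and these can be prescribed arbitrarily. We write
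\[
\delta(B):=\ww_M(\beta_*B)\in\Z,\qquad m(B):=e(B)\in\Z,\qquad\text{so that}\quad \ww(B)=\delta-\eps m .
\]

Fix a compatible almost complex structure on $Z$. Its horizontal lift and the complex structure of the fibers define an almost complex structure $J_N$ on $N$, which lifts to the blow-up. For both coupling forms, the horizontal and vertical subspaces are orthogonal, the vertical part is K\"ahler, and the horizontal part differs from $\ww_M|_Z$ by $O(\eps_0)$. We take $\eps_0$ so small that both forms tame $J_N$.

We call a tame $J$ on $M$ \textbf{adapted} if it equals $J_N$ on $N_{\eps'}(Z)$. An adapted $J$ lifts to an $\ww$-tame structure $\tJ$ on $X$, for which $\beta$ is holomorphic and $E$ is an almost complex submanifold.

\subsection{Lines versus their proper transforms}

Let $J$ be adapted, and let $[v]\in\cN(A,J)$. Near $v^{-1}(Z)$, the map $v$ consists of a holomorphic map to $Z$ and a holomorphic section of the pullback of $N$. Since $v$ does not lie in $Z$, this section has isolated zeros of finite order. Hence $v$ lifts to a $\tJ$-holomorphic sphere in $X$, its \textbf{proper transform}, whose class satisfies
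\begin{equation}\label{eq:transform}
\delta=1,\qquad m\geq1,\qquad\text{and so has area at most } 1-\eps .
\end{equation}

For $B\in H_2(X;\Z)$, let $\cM(B)$ denote the space of $\tJ$-holomorphic spheres $u$ of class $B$ with $u(\infty)=x$, modulo the M\"obius transformations which fix $\infty$. It is \textbf{regular} if each $D_u$ is surjective on the sections which vanish at $\infty$. If $m(B)=1$, then by positivity of intersections $u$ meets $E$ exactly once, transversely. In this case we normalize $u$ so that $u(0)\in E$, which leaves the group $\C^*$ of reparametrizations.

\begin{lemma}\label{lem:transform}
Suppose that $\delta(B)=m(B)=1$, that $\cM(B)$ is regular, and that no $\tJ$-holomorphic sphere with $\delta=1$ and $m\geq2$ passes through $x$. Then $\cN(\beta_*B,J)$ is regular, and $u\mapsto\beta\circ u$ is an orientation preserving diffeomorphism $\cM(B)\to\cN(\beta_*B,J)$.
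\end{lemma}

\begin{proof}
The map is a bijection, its inverse being the proper transform. Fix $u$ and put $v:=\beta\circ u$. Let $D^s_u$ and $D^s_v$, for $s\in[0,1]$, be the linear paths from the linearized operators to their complex linear parts. We let them act on the sections which vanish at $\infty$ and which at $0$ are tangent to $E$, respectively to $Z$. Since $u$ is transverse to $E$, the condition at $0$ can be achieved by an infinitesimal reparametrization, and so $D_u^0$ is surjective.

The bundle map $d\beta:u^*TX\to v^*TM$ is complex linear, is invertible away from $0$, and sends $TE$ to $TZ$. Since $\beta$ is holomorphic, it intertwines $D^s_u$ with $D^s_v$ for every $s$. The two indices are $2c_1(B)-2$ and $2c_1(\beta_*B)-2c$, and these are equal by \eqref{eq:classes}.

Choose a finite-dimensional complex vector space $G$ of smooth $(0,1)$-forms, supported away from $0$, such that $G$ spans the cokernel of $D^s_u$ and $d\beta(G)$ spans the cokernel of $D^s_v$ for all $s$. Then
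\[
d\beta:(D^s_u)^{-1}(G)\to(D^s_v)^{-1}(d\beta(G))
\]
is an injection between spaces of the same dimension, hence an isomorphism. Thus $d\beta$ identifies the kernels and the cokernels of the two operators. For $s=0$ this gives regularity and shows that the bijection is a diffeomorphism. The induced isomorphism of determinant lines is continuous in $s$, and for $s=1$ it comes from complex linear maps. Hence it preserves orientations.
\end{proof}

\section{A torsion family of spheres through every point}\label{sec:main}

We now take $r=k$. By Lemmas~\ref{lem:lines} and~\ref{lem:transform}, the spheres of area $1-\eps$ through a point of $X$ should be governed by the class $[F]\in H_*(Z;\Z)$, and we want this class to be nonzero and torsion. There are two difficulties.

\begin{problem}
If $Z$ is a complex submanifold, then $F$ is either empty or has positive volume. It is never a nonzero torsion class.
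\end{problem}

\begin{problem}
The blow-up $X$ need not be semipositive, so the general theory does not provide a GW-pseudocycle.
\end{problem}

We deal with them as follows.

\begin{solution}
Take for $Z$ a family of hyperplanes parametrized by a projective surface. We let the hyperplane depend on the parameter nonholomorphically, but so slowly that $Z$ is symplectic.
\end{solution}

\begin{solution}
Work below area $1$. For large $k$ and small $\eps$, the only spheres of negative Chern number which can appear in a limit use more than half of this area, and so they cannot be multiply covered.
\end{solution}

\subsection{A slowly varying family of hyperplanes}

By the Godeaux--Serre construction \cite{Se}, there is a smooth complex projective surface $W$ with $\pi_1(W)=\Z/p$. The torsion subgroup of $H^2(W;\Z)$ is then $\Z/p$. Let $K\to W$ be a Hermitian line bundle such that $c_1(K)$ has order $p$. Since $W$ has real dimension $4$, there are smooth sections $\varphi_0,\varphi_1,\varphi_2$ of $K$ with $\sum|\varphi_i|^2=1$. For $k\geq2$ define
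\[
Z:=\big\{([w],y)\in\CP^k\times W \;\big|\; \varphi_0(y)w_0+\varphi_1(y)w_1+\varphi_2(y)w_2=0\big\}.
\]
This is a $\CP^{k-1}$-bundle over $W$, and it is the zero set of a section $s$ of $\mathcal{O}(1)\boxtimes K$.

Let $\ww_W$ be the restriction of the Fubini--Study form under some projective embedding of $W$, and give $\CP^k\times W$ the K\"ahler form $\ww_{\FS}\oplus\nu\ww_W$ for an integer $\nu\geq 1$. Along $Z$, the derivative of $s$ in the first factor is complex linear, and its norm is a universal positive constant. The derivative in the second factor has norm at most $C\nu^{-1/2}$, where $C$ does not depend on $k$ or $\nu$. We may therefore fix $\nu$ so that $|\delbar s|<|\partial s|$ along $Z$ for all $k$. This inequality implies that $Z$ is a symplectic submanifold \cite{Do}.

The $\nu$th Veronese map, suitably normalized, multiplies the Fubini--Study form by $\nu$. Hence for some $k\geq7$, which we now fix, $(W,\nu\ww_W)$ embeds symplectically in $\CP^{k-1}$. In this way
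\[
Z\subset\CP^k\times\CP^{k-1}\subset M=\CP^k\times\CP^k
\]
becomes a symplectic submanifold as in \S\ref{sec:lines}, with $c=k-1$.

\begin{lemma}\label{lem:fiber}
The class $[F]\in H_2(Z;\Z)$ is torsion, and its image in $H_2(W;\Z)$ has order $p$.
\end{lemma}

\begin{proof}
We have $F=\{x_1\}\times\{y\mid s(x_1,y)=0\}$, which is the zero set of a transverse section of $K$. Its class in $W$ is therefore Poincar\'e dual to $\pm c_1(K)$. By the Leray--Hirsch theorem $H^2(Z;\Q)=H^2(W;\Q)\oplus\Q h_1$, and both summands vanish on $[F]$.
\end{proof}

Choose $\eps<\eps_0$ such that $1/\eps$ is an integer which is at least $10$, and let $(X,\ww)$ be the blow-up of \S\ref{subsec:blowups}. It is simply connected, and its dimension is $2n=4k$.

\subsection{Homology classes of small area}

By \eqref{eq:classes}, a class $B\in H_2(X;\Z)$ has
\[
\ww(B)=\delta-\eps m\in\eps\Z,\qquad c_1(B)=(k+1)\delta-(k-2)m .
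\]

\begin{lemma}\label{lem:numerics}
Suppose that $0<\ww(B)<1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\delta\geq2$, then $c_1(B)<3-n$.
\item If $\delta=1$, then $m\geq1$ and $c_1(B)=3-(k-2)(m-1)$. If in addition $c_1(B)\geq3-n$, then $\ww(B)>1/2$.
\item If $\delta=0$, then $c_1(B)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) we have $m>10(\delta-1)\geq5\delta$, and so $c_1(B)<(11-4k)\delta\leq22-8k<3-2k$. In case (b), the inequality $\ww(B)<1$ gives $m\geq1$. The inequality $c_1(B)\geq3-2k$ gives $m-1\leq2k/(k-2)<3$, and then $\ww(B)\geq1-3\eps$. In case (c) we have $m<0$.
\end{proof}

Every simple sphere through $x$ has injective points outside $\beta^{-1}(N_{\eps'}(Z))$, where an adapted structure may be perturbed freely. We can therefore fix an adapted $J$ such that all moduli spaces of simple $\tJ$-holomorphic spheres through $x$ are regular \cite[\S3.4]{MS}, \cite[\S4.6]{We}. In class $B$ this moduli space has dimension $2c_1(B)-4$.

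\begin{lemma}\label{lem:smooth}
Consider a genus-zero $\tJ$-holomorphic stable map which passes through $x$ and has area strictly between $0$ and $1$. It has exactly one nonconstant component. This component is simple, and its class has $\delta=m=1$.
\end{lemma}

\begin{proof}
Some nonconstant component passes through $x$; let $B'$ be the class of the underlying simple sphere. The image of this sphere under $\beta$ is a nonconstant $J$-holomorphic sphere, so $\delta(B')\geq1$. By regularity $c_1(B')\geq2$. Lemma~\ref{lem:numerics} now forces $\delta(B')=m(B')=1$. Thus $\ww(B')=1-\eps$, and since all areas lie in $\eps\Z$, no area is left over.
\end{proof}

Let $B$ be a class with $\delta=m=1$, so that $c_1(B)=3$. By Lemma~\ref{lem:smooth}, $\cM(B)$ is a closed oriented surface, and Lemma~\ref{lem:transform} applies to it. Its universal curve is a sphere bundle $\cC\to\cM(B)$ with two disjoint sections $0$ and $\infty$, and with an evaluation map $ev:\cC\to X$. We define
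\[
\Theta_B:=ev_*[\cC]\in H_4(X;\Z).
\]
The map $ev$ is transverse to $E$, and $ev^{-1}(E)$ is the section $0$. Consider the homomorphism $H_4(X;\Z)\to H_2(E;\Z)\to H_2(Z;\Z)$ which intersects with $E$ and then applies $\beta$. By Lemmas~\ref{lem:transform} and~\ref{lem:lines}, it sends $\Theta_B$ to
\begin{equation}\label{eq:gysin}
(\beta\circ ev_0)_*[\cM(B)]=\begin{cases}[F]&\text{if }\beta_*B=A_2,\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $B_0$ be the class with $\beta_*B_0=A_2$ and $m(B_0)=1$. By Lemma~\ref{lem:fiber}, $\Theta_{B_0}$ maps to an element of order $p$ in $H_2(W;\Z)$. In particular $\Theta_{B_0}\neq0$.

\subsection{The spheres persist for every almost complex structure}

\begin{proposition}\label{prop:persist}
For every tame $J_1$ on $X$, every point lies on a genus-zero $J_1$-holomorphic stable map of class $B_0$.
\end{proposition}

\begin{proof}
Suppose that some point does not. After applying a Hamiltonian diffeomorphism, we may assume that this point is $x$. By Gromov compactness, the same then holds for all pairs close to $(J_1,x)$. By Gromov compactness and the implicit function theorem, for all pairs close to $(\tJ,x)$ the moduli space of class $B_0$ through the point remains a regular closed surface, whose universal curve represents $\Theta_{B_0}$.

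We may therefore perturb $\tJ$ and $J_1$, and join them by a path $\{J_t\}$ as in \ref{S2}. We may also perturb $x$ so that it is a regular value of the first evaluation map on each of the countably many manifolds in \ref{S2}. The spheres of class $B_0$ through $x$ are simple, because $\delta(B_0)=1$. As $t$ varies they form an oriented $3$-manifold, and its universal curve is an oriented $5$-manifold whose boundary represents $\Theta_{B_0}$. We claim that the evaluation map on this $5$-manifold is a cobordism of pseudocycles.

Its omega limit set lies in the union of the images of the stable maps of class $B_0$ through $x$ which have at least two nonconstant components. Apply \ref{S1} to such a stable map, and write $B_0=\sum_{i\geq1} n_iB_i$. Since $B_0$ is primitive, there are at least two terms: otherwise the image would be a single simple sphere of class $B_0$, which by area is covered by only one component. Each $B_i$ satisfies $0<\ww(B_i)<1$, and by \ref{S2} it satisfies $c_1(B_i)\geq3-n$.

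By Lemma~\ref{lem:numerics}(a), every $\delta(B_i)$ is at most $1$. By Lemma~\ref{lem:numerics}(b), at most one term has $\delta(B_i)=1$, and this term has $n_i=1$. Since $\sum n_i\delta(B_i)=1$, there is exactly one such term, and all other terms have $\delta(B_i)=0$. By Lemma~\ref{lem:numerics}(c), these have positive Chern number. It follows that
\[
\sum_{i\geq 1} c_1(B_i)\leq\sum_{i\geq 1} n_ic_1(B_i)=3 .
\]
Hence the omega limit set is covered by the second evaluation map on spaces of simple stable maps which have two marked points, at least one node, and Chern number at most $3$, and whose first marked point is sent to $x$. By \ref{S2}, these spaces have dimension at most
\[
(2n-6+6+4-2+1)-2n=3 .
\]
This proves the claim. Theorem~\ref{thm:zinger} now gives $\Theta_{B_0}=0$, a contradiction.
\end{proof}

\subsection{Vanishing of the polyfold invariants}

Let $B$ be a class with $\delta=m=1$. Let $L\to\cM(B)$ be the normal bundle of the section $0$ of $\cC$, and let $t\in H^2(\cC)$ be the class dual to this section. The section $\infty$ is sent to the point $x$. Hence by the Thom isomorphism, every $a\in H^*(X;\Q)$ of positive degree satisfies
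\begin{equation}\label{eq:thom}
ev^*a=\bar a\cdot t\qquad\text{for a unique }\bar a\in H^{\deg a-2}(\cM(B);\Q).
\end{equation}
If $\deg a=2$, then $\bar a$ is the constant $a(B)$.

\begin{lemma}\label{lem:torsion}
We have $\int_{\cM(B)}c_1(L)=0$, and $\int_{\cM(B)}\bar a=0$ for all $a\in H^4(X;\Q)$. In particular, $\Theta_B$ is a torsion class.
\end{lemma}

\begin{proof}
By \eqref{eq:gysin} and Lemma~\ref{lem:fiber}, every class pulled back from $H^2(Z;\Q)$ by $\beta\circ ev_0$ has integral zero over $\cM(B)$. Restricting \eqref{eq:thom} to the section $0$ gives
\[
ev_0^*(h_1+h_2)=c_1(L)=ev_0^*e .
\]
This proves the first assertion. Since $H^2(E;\Q)=H^2(Z;\Q)\oplus\Q e$, it also shows that $\int ev_0^*b=0$ for every $b\in H^2(E;\Q)$.

Now $\int\bar a=\langle a,\Theta_B\rangle$, and $H^4(X;\Q)$ is spanned by the products $h_ih_j$ and by the Gysin images of the classes $b\in H^2(E;\Q)$. For $a=h_ih_j$ the pairing is a multiple of $\int_{\cC}t^2=\int c_1(L)=0$. For the Gysin image of $b$ it equals $\int ev_0^*b=0$.
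\end{proof}

\begin{proposition}\label{prop:vanish}
If $0<\ww(B)<1$, then every polyfold GW-invariant of $X$ in class $B$ with a point insertion vanishes.
\end{proposition}

\begin{proof}
We compute with $\tJ$, and represent the point class by $x$. If $\delta(B)\leq0$, then no stable map of class $B$ passes through $x$, since its image under $\beta$ would have positive area. By \ref{P1} we may thus assume that $\delta(B)\geq1$. Lemma~\ref{lem:numerics} then gives $c_1(B)\leq3$.

Suppose that the genus $g$ is positive. Since $X$ is simply connected, it has no homology in codimension $1$. By \ref{P2}, in a nonzero invariant all arguments other than the point have codimension at least $2$, and so
\[
2n+2(l-1)\leq2c_1(B)+(2n-6)(1-g)+2l .
\]
This says that $c_1(B)\geq2+g(n-3)$, which is impossible.

Suppose that $g=0$. By Lemma~\ref{lem:smooth} and \ref{P1}, we may assume that $\delta(B)=m(B)=1$. Let $Q$ be the compact complex manifold of genus-zero stable maps of degree one to $\CP^1$ with $l$ marked points, the first of which is sent to $\infty$. The circle acts on $Q$ by rotating the target. By Lemma~\ref{lem:smooth}, the stable maps of class $B$ with $l$ marked points, the first of which is sent to $x$, form the closed oriented manifold
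\[
\CM:=S(L)\times_{S^1}Q\longrightarrow\cM(B),
\]
where $S(L)$ is the unit circle bundle. The nodal maps have codimension at least $2$ in $\CM$. Generic representatives of the remaining constraints avoid them and are transverse to the rest. So by \ref{P1}, the invariants in question are the integrals
\[
\int_{\CM}ev_2^*a_2\cdots ev_l^*a_l\cdot st^*\gamma,\qquad a_i\in H^*(X;\Q),\quad\gamma\in H^*(\CM_{0,l};\Q),
\]
where $st$ is the stabilization of the domain.

The map $st$ is induced by an invariant map on $Q$. Each $ev_i$ factors through $\cC=S(L)\times_{S^1}\CP^1$, by a map which is induced by an equivariant map $Q\to\CP^1$. By \eqref{eq:thom}, the integrand is therefore a product of some of the classes $\bar a_i$ with a class which comes from the equivariant cohomology of $Q$. Integration over $Q$ turns the latter into a polynomial in $c_1(L)$. No $\bar a_i$ has degree one, because $H^3(X;\Q)\cong H^3(M;\Q)\oplus H^1(Z;\Q)=0$. Since $\cM(B)$ is a surface, the integral is a linear combination of the numbers in Lemma~\ref{lem:torsion}, and so it vanishes.
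\end{proof}

\begin{proof}[Proof of the main result]
Since $\ww(B_0)=1-\eps$, the existence of the spheres in (i) follows from Proposition~\ref{prop:persist}. The class $\Theta_{B_0}$ is torsion by Lemma~\ref{lem:torsion}, and it maps to an element of order $p$. Statement (ii) is Proposition~\ref{prop:vanish}. Finally, (i) gives $w(X)\leq1-\eps$, while \eqref{eq:lower} gives $w(X)\geq w(X\setminus E)\geq1-\eps$.
\end{proof}

The torsion is responsible for the loss of width. If we take $K$ to be trivial and $\varphi=(1,0,0)$, then $Z=\CP^{k-1}\times W$, and the blow-up is a projective manifold. For small $\eps$ it contains the open ball $\{\mu_1+\mu_2>1\}$, which has capacity $1$.

\section{Ball embeddings and stable homotopy}\label{sec:homotopy}

We return to the general setting of \S\ref{sec:lines}. So far we have used only the homology class of the moduli space of lines. We now keep track of its tangent bundle as well.

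\subsection{Aside on normal bordism}

Let $P$ be the homotopy fiber of $f$, that is,
\[
P:=\{(z,\gamma)\mid z\in Z,\ \gamma\text{ is a smooth path in $\CP^r$ from $f(z)$ to $x_1$}\}.
\]
Let $\tau$ be the pullback to $P$ of the virtual bundle $TZ-f^*T\CP^r$. The \textbf{normal bordism group} $\Omega(P;\tau)$ consists of the bordism classes of closed manifolds of dimension $\dim Z-2r$, equipped with a map to $P$ and a stable isomorphism between the tangent bundle and the pullback of $\tau$. The fiber $F$ maps to $P$ by constant paths, and $df$ identifies $TF$ stably with $\tau$. This defines an element
\[
\chi(f)\in\Omega(P;\tau).
\]

\begin{theorem}[{\cite[Thm.~1.10]{Kos}, \cite[Thm.~A]{KW}}]\label{thm:hq}
Suppose that $\dim Z\leq4r-3$. Then $f$ is homotopic to a nonsurjective map if and only if $\chi(f)=0$.
\end{theorem}

\subsection{The normal bordism class of the moduli space of lines}

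\begin{proposition}\label{prop:bordism}
Suppose that $2\leq r\leq k$, that $\dim Z\leq4r-4$, and that $\chi(f)\neq0$. Then for every tame $J$ on $M$, every point of $M\setminus Z$ lies on a $J$-holomorphic sphere of class $A_2$ which meets $Z$.
\end{proposition}

\begin{proof}
After applying a Hamiltonian diffeomorphism supported in $M\setminus Z$, we may assume that the point is $x$. Suppose that $\cN(A_2,J)$ is empty. Then Lemma~\ref{lem:lines} gives a compact moduli space $\cW$ with
\[
\partial\cW=F,\qquad\dim\cW=\dim Z-2r+1\leq2r-3 .
\]
We will turn $\cW$ into a null-bordism of $\chi(f)$.

Let $\cV$ be the space of all smooth maps $v:S^2\to M$ of class $A_2$ with $v(\infty)=x$ and $v(0)\in Z$. Let $\cV_h$ be its homotopy quotient by $\C^*$, so that there is a tautological map $\cW\to\cV_h$. For $v\in\cV$, consider a tame almost complex structure and a real Cauchy--Riemann operator on $v^*TM$, acting on the sections which vanish at $\infty$ and are tangent to $Z$ at $0$. These choices form a contractible space. Their index bundle, minus the Lie algebra of $\C^*$, is thus a virtual bundle $\ind$ over $\cV_h$. Regularity gives a stable isomorphism $T\cW\cong\ind\oplus\R$, which extends the isomorphism $TF\cong\ind$ on the boundary.

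\textit{Step 1: a map $P\to\cV_h$.} Let $\widetilde P\to P$ be the principal $\C^*$-bundle of triples $(z,\gamma,\hat g)$, where $\hat g\in\C^k\setminus\{0\}$ represents $g(z)\in\CP^{k-1}$. Fix a smooth function $\kappa:[0,\infty]\to[0,1]$ which equals $0$ near $0$ and $1$ near $\infty$. To a triple we associate the map $v=(v_1,v_2)$ given by
\[
v_1(\zeta):=\gamma\big(\kappa(|\zeta|/|\hat g|)\big),\qquad v_2(\zeta):=[\zeta:\hat g].
\]
This defines an equivariant map $\widetilde P\to\cV$, and hence a map $P\simeq\widetilde P_h\to\cV_h$. On $F$ it is the tautological map.

\textit{Step 2: this map is $(2r-2)$-connected.} Both $\widetilde P$ and $\cV$ are fibrations over $Z$, so it suffices to compare their fibers. Let $\Pi_1$ be the space of paths from $f(z)$ to $x_1$, and let $\Pi_2$ be the space of paths from $g(z)$ to $x_2$. Restricting a sphere to the positive real axis, we obtain maps
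\[
\widetilde P_z=\Pi_1\times\C^*\longrightarrow\cV_z\longrightarrow\Pi_1\times\Pi_2 .
\]
The homotopy fiber of the second map is one component of the double loop space of $M$. This is $(2r-2)$-connected, because $\pi_i(M)=0$ for $3\leq i\leq2r$. The composition is homotopic to the product of the identity of $\Pi_1$ with a map $\C^*\to\Pi_2$. As $\hat g$ goes once around a circle, the corresponding paths sweep out a line, so this map is an isomorphism on $\pi_1$. Moreover $\pi_i(\Pi_2)=0$ for $2\leq i\leq2k-1$. Hence the second map and the composition are both isomorphisms on $\pi_i$ for $i\leq2r-2$, and so is the first map.

\textit{Step 3: the pullback of $\ind$ to $P$ is $\tau$.} Use $J_{\mathrm{std}}$. Trivialize $v_1^*T\CP^r$ by parallel transport along $\gamma$, and take the standard operator $\delbar$ in this trivialization. It is bijective on the sections which vanish at $\infty$. On $v_2^*T\CP^k$, take the operator $\delbar$ of the holomorphic structure. It is surjective on the sections which vanish at $\infty$, and evaluation at $0$ identifies its kernel, modulo the Lie algebra of $\C^*$, with $T_{g(z)}\CP^k$. Imposing the condition at $0$ subtracts $N_z$. Thus over $P$,
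\[
\ind\cong g^*T\CP^k-N\cong TZ-f^*T\CP^r=\tau .
\]
Over $F$ these operators are the actual linearizations. The resulting isomorphism $TF\cong\tau$ is the one which presents $F$ as the transverse intersection of $Z$ with $\{x_1\}\times\CP^k$, and this is the isomorphism used to define $\chi(f)$.

By Step 2, the map $\cW\to\cV_h$ lifts to $P$ up to a homotopy relative to $F$. By Step 3, the lift is a null-bordism of $\chi(f)$. This is a contradiction.
\end{proof}

\subsection{The Gromov width of the complement}

For the flexible half of Theorem~\ref{thm:dichotomy} we use a consequence of Gromov's $h$-principle for isosymplectic embeddings \cite[\S3.4.2]{Gpdr}, \cite[\S12.1]{EM}. Suppose that a symplectic manifold has dimension at least $2\dim Z+4$. Then every map from $Z$ to it which pulls back the symplectic class to the symplectic class is homotopic to a symplectic embedding, and homotopic symplectic embeddings are isotopic through symplectic embeddings. (In this range the formal data exist and are unique up to homotopy.)

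\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose that $f$ is not homotopic to a nonsurjective map, so that $\chi(f)\neq0$ by Theorem~\ref{thm:hq}. Consider an embedded closed ball of capacity $a$ in $M\setminus N_\eps(Z)$. It is disjoint from $N_{\eps'}(Z)$ for some $\eps'>\eps$. Form the blow-up with this $\eps'$, and choose an adapted $J$ which is standard on the ball. By Proposition~\ref{prop:bordism}, a $J$-holomorphic sphere of class $A_2$ joins the center of the ball to $Z$. By \eqref{eq:transform}, its proper transform has area at most $1-\eps$. The ball is unaffected by the blow-up, so monotonicity in $X$ gives $a\leq1-\eps$. Together with \eqref{eq:lower}, this shows that the width is $1-\eps$.

Now suppose that $f$ is homotopic to a nonsurjective map, and hence to a map into $\CP^{r-1}$. The product $\CP^{r-1}\times\CP^{k-1}$ has dimension at least $2k\geq2\dim Z+4$. Thus the inclusion of $Z$ is homotopic to a symplectic embedding into this product, and the two are isotopic through symplectic embeddings in $M$. Such an isotopy of submanifolds is induced by an ambient symplectic isotopy \cite[Prop.~4]{Au}. So a symplectomorphism of $M$ carries $Z$ into $\{\mu_1=\mu_2=0\}$. For small $\eps$ it carries $N_\eps(Z)$ into the complement of $\{\mu_1+\mu_2>1\}$, which is an open ball of capacity $1$. The width is therefore at least $1$, and it is at most $w(M)=1$ by \cite{G}.
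\end{proof}

\subsection{Realizing every stable homotopy class}

\begin{proof}[Proof of Corollary~\ref{cor:stems}]
Put $r:=j+3$, and represent $\alpha$ by a smooth map $S^{2r+1+j}\to S^{2r+1}$, constant if $\alpha=0$. Choose $i\in\{0,1\}$ so that the torus $T:=T^{2r+1+j}\times T^i$ has even dimension. Then $\dim T\leq4r-4$. Give $T$ a linear symplectic form $\sigma$ with integral periods. Consider the compositions
\[
\tilde f_\alpha:T\to T^{2r+1+j}\to S^{2r+1+j}\xrightarrow{\ \alpha\ }S^{2r+1},\qquad f_\alpha:T\xrightarrow{\ \tilde f_\alpha\ }S^{2r+1}\to\CP^r .
\]
Here the unlabeled arrows are the projection, the collapse of the complement of a small ball, and the Hopf fibration.

The form $f_\alpha^*\ww_{\FS}$ is exact. By Tischler's theorem \cite{Ti}, every closed $2$-form with integral periods on a closed manifold is the pullback of $\ww_{\FS}$ by a map to some projective space. We thus find $g_\alpha$ with $g_\alpha^*\ww_{\FS}=\sigma-f_\alpha^*\ww_{\FS}$. Taking the Segre product with an embedding into a real projective space, on which $\ww_{\FS}$ vanishes, we may assume that $g_\alpha$ is an embedding. Since $\pi^s_j$ is finite, all the $g_\alpha$ may be taken to have the same target $\CP^{k-1}$, with $k\geq\dim T+2$. Then $(f_\alpha,g_\alpha)$ is a symplectic embedding of $(T,\sigma)$, and we let $Z_\alpha$ be its image.

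The classes $h_1$ and $h_2$ pull back to $0$ and $[\sigma]$ for every $\alpha$. Hence the tori are homologous. For the same reason, their normal bundles are stably isomorphic as complex vector bundles. As these bundles are in the stable range, they are isomorphic, and the tori have symplectomorphic neighborhoods.

The map $f_0$ is constant. By Theorems~\ref{thm:dichotomy} and~\ref{thm:hq}, it remains to show that $\chi(f_\alpha)\neq0$ when $\alpha\neq0$. The standard framing of $T$ and parallel transport along $\gamma$ trivialize $\tau$ over $P$. Let $O\subset S^{2r+1}$ be the Hopf circle over $x_1$, and define $P\to O\times T^i$ as follows. The first component of the image of $(z,\gamma)$ is the endpoint of the horizontal lift of $\gamma$ which starts at $\tilde f_\alpha(z)$, and the second is the projection of $z$. Taking the preimage of a regular value in $O\times T^i$ gives a homomorphism from $\Omega(P;\tau)$ to the framed bordism group $\pi^s_j$.

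On $F=\tilde f_\alpha^{-1}(O)$, the first component of this map is $\tilde f_\alpha$. The preimage of a regular value is therefore a regular fiber of $\alpha$, lying in the small ball, with its Pontryagin framing. Hence $\chi(f_\alpha)$ is sent to $\pm\alpha$.
\end{proof}

\section{A semipositive manifold with vanishing polyfold invariants}\label{sec:k3}

We end with the proof of Theorem~\ref{thm:k3}. A rational curve in a K3 surface disappears when the complex structure is moved in its twistor family. We arrange that the twistor parameter takes values in a nontrivial line bundle with torsion Chern class, so that it must vanish somewhere.

\subsection{A flat bundle of K3 surfaces}

Let $S\to\CP^1$ be an elliptic K3 surface whose Picard group is generated by the fiber and a section. The section is a rational curve of square $-2$, and we denote its class by $A$. The fiberwise involution $\iota$ acts trivially on the Picard group, and changes the sign of the holomorphic $2$-form $\Omega$. The Ricci-flat K\"ahler form $\ww_S$ in an ample class is $\iota$-invariant. Its twistor family contains complex structures $J_t$, for $t\in\C$ with $|t|<1$, which are tamed by $\ww_S$. After normalizing $\Omega$, their holomorphic $2$-forms are
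\[
\Omega_t=\Omega+2t\ww_S-t^2\overline\Omega .
\]
Thus $\iota$ carries $J_t$ to $J_{-t}$. The integral of $\Omega_t$ over a class of positive area is a nonzero polynomial in $t$. Hence $J_t$ has no nonconstant curves for all but countably many $t$.

Let $T=\C^2/\Lambda$ be a complex torus without curves, let $a\in T$ have order two, and put
\[
Y:=(T\times T)\big/\big((z,w)\sim(z+a,-w)\big).
\]
This is a flat K\"ahler manifold without curves, and $\Lambda/2\Lambda$ is a direct summand of $H_1(Y;\Z)$. Choose $\theta\in H^1(Y;\Z/2)$ which is nonzero on this summand. Then $\theta$ does not lift to $\Z/4$, and so $\theta^2=\mathrm{Sq}^1\theta\neq0$. Let $Y'\to Y$ be the double cover defined by $\theta$. We set
\[
X':=S\times Y',\qquad X:=X'/(\Z/2),
\]
where $\Z/2$ acts by $\iota$ and by the deck transformation. Then $X$ is a K\"ahler manifold of real dimension $12$ with torsion first Chern class, and so it is semipositive.

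\subsection{Comparing the polyfold invariants and the pseudocycle}

\begin{proposition}\label{prop:k3vanish}
The polyfold GW-invariants of $X$ vanish in every genus and in every class $B\neq0$.
\end{proposition}

\begin{proof}
In the GW-polyfold of $X$, the stable curves which lift to $X'$ form an open and closed subset $\cZ^0$. For the integrable structure, every holomorphic stable map lies in a fiber of $X\to Y$, and hence belongs to $\cZ^0$. So the invariants may be computed on $\cZ^0$.

The union of the GW-polyfolds of $X'$, over all classes which project to $B$, is a two-sheeted covering of $\cZ^0$, and this covering intertwines the Cauchy--Riemann sections. A regular perturbation therefore pulls back to a regular perturbation; compare \cite{Snat}. It follows that twice any invariant of $X$ is a finite sum of invariants of $X'$ in nonzero classes. These all vanish, because for generic $t$ the tame structure $J_t\oplus J_{Y'}$ has no nonconstant curves.
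\end{proof}

We also write $A$ for the image of the section class in $H_2(X;\Z)$. The elliptic fibration descends to a map $X\to\CP^1$, and the pullback $\lambda\in H^2(X;\Z)$ of the generator satisfies $\lambda(A)=1$. Thus $A$ is primitive. By \cite[Thm.~6.6.1]{MS}, for generic tame $J$ the spheres of class $A$ with three marked points define a pseudocycle in $X^3$, whose cobordism class does not depend on $J$.

\begin{proposition}\label{prop:k3nonzero}
The class of this pseudocycle in $H_*(X^3;\Z/2)$ is nonzero.
\end{proposition}

\begin{proof}
Let $s:Y'\to\C$ be a small smooth function which is transverse to $0$ and odd under the deck transformation. Its zero set descends to a submanifold $D\subset Y$ which is dual to $\theta^2$. The tame structure $J_{s(y)}\oplus J_{Y'}$ descends to $X$, and the projection to $Y$ is holomorphic.

A genus-zero stable map of class $A$ lies in a fiber $(S,J_t)$, where $t=s(y)$. If $s$ is small enough, then by Gromov compactness its class in $H_2(S;\Z)$ is represented by a $J_0$-holomorphic stable map, and so lies in the Picard group. This group injects into $H_2(X;\Q)$ because it is $\iota$-invariant, and so the class is $A$. Then $0=\int_A\Omega_t=2t\ww_S(A)$. Hence $t=0$, and the stable map is the section. The moduli space is therefore identified with $D$.

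We check regularity by the argument familiar from \cite{BL}. Let $u$ be the section in the fiber over $y\in D$. The linearized operator on $u^*TS\oplus T_yY$ is triangular. On the second summand it is surjective, and its kernel consists of the constants $\eta\in T_yY$. On $u^*TS\cong\mathcal{O}(2)\oplus\mathcal{O}(-2)$, its cokernel is identified with $\C$ by pairing with $\Omega(du,\cdot)$. In conformal coordinates,
\[
u^*\Omega_t(\partial_1,\partial_2)=\Omega_t(\partial_1u,\ \partial_2u-J_t\partial_1u).
\]
Differentiating at $t=0$ and integrating, we see that the image of $\eta$ in this cokernel is a fixed nonzero multiple of $2\ww_S(A)\,ds(\eta)$. Since $ds$ is surjective, $u$ is regular.

The moduli space is compact and regular, so it changes only by an isotopy when the almost complex structure is made generic. Hence the pseudocycle represents the same class as the threefold fiber product of the universal curve over $D$. Take the cap product of this class with $\lambda\times\lambda\times\lambda$, and push it forward to $Y$ through the first factor. The result is $[D]$, which is nonzero modulo $2$.
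\end{proof}

If some tame $J$ had no stable map of class $A$, then by Gromov compactness neither would a nearby generic one, and the pseudocycle would be empty. Propositions~\ref{prop:k3vanish} and~\ref{prop:k3nonzero} therefore prove Theorem~\ref{thm:k3}.

\end{document}
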